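# Repeated games with frequent actions converge to their continuous-time limit

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study repeated games with imperfect public monitoring through Brownian and Poisson signals. We prove that, at fixed discount rates, the set of perfect public equilibrium payoffs converges to that of the continuous-time game as the period length tends to zero. The theorem allows any number of players and unequal discounting. It assumes pairwise identifiability, generic payoffs and a full-dimensional limit. The last condition is not needed for two players with Brownian signals and a common discount rate, which is Sannikov's setting. At most countably many common discount rates must be excluded, and an example shows that exceptions do occur.

## 1. Introduction

Sannikov [13] computed the set $E(r)$ of perfect public equilibrium (PPE) payoffs of two-player continuous-time games with Brownian monitoring and discount rate $r$. These games are meant to describe repeated games with a short period $\Delta$, and he left the connection as a question for future work. Does the discrete-time PPE payoff set $E_\Delta(r)$ converge to $E(r)$ as $\Delta\to0$ with $r$ fixed? The difficulty is that discrete-time incentive constraints must hold exactly, while equilibrium sets are generally not lower semicontinuous.

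**Previous results on the limit.**

- Abreu, Milgrom and Pearce [1], Fudenberg and Levine [8, 9] and Sannikov and Skrzypacz [14] take limits in special classes: symmetric partnership equilibria, games with one long-run player, and Cournot duopoly.
- Sannikov and Skrzypacz [15] treat general two-player games with Brownian and Poisson signals. Their payoff bound becomes tight when $r$ also tends to zero. Sugaya and Wolitzky [18] prove a folk theorem in a joint limit of patience and monitoring.
- Staudigl and Steg [17] approximate the continuous-time game by discrete-time games in the sense of weak convergence. Sadzik and Stacchetti [12] obtain limits in the principal–agent problem.

To my knowledge, convergence of the exact PPE payoff sets at fixed $r$ has remained open even in Sannikov's setting.

**Previous results in continuous time.** Bernard [4] characterises $E(r)$ for two players with Brownian and Poisson signals. For $N$ players and Brownian signals, Bernard and Frei [5] prove a folk theorem. Staudigl [16] and Faingold and Sannikov [7] give viscosity-solution characterisations in that setting, the latter through the support function.

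**What is new.** The main results are the convergence theorem (Theorem 1 and Corollary 2) and the necessity of its exceptional set (Proposition 4). Under the same hypotheses, the proof characterises the closure of $E(r)$ for $N$ players with Poisson signals and unequal discounting.

**Method.** Our argument resembles one of Possamaï and Rossato [11, Section 5 and Appendix D], whose model motivates our inclusion of unequal discounting. They reduce a contracting problem with accidents and unequal discounting to a nonlocal obstacle problem, in which jumps of the continuation utility must stay in a half-line. They handle this state-dependent constraint with a comparison theorem that exploits the concavity of supersolutions.

Here the analogue of the half-line is the unknown convex payoff set. The obstacle is an artificial "parachute": a set of payoff vectors with which the players may be paid off at any time. A comparison lemma based on convexity shows that the parachute is never needed. This produces a single set that is self-generating in continuous time and for all small $\Delta$. We also use Perron's method and Jensen's lemma [6], the limit scheme of Barles and Souganidis [3], and the transfers along hyperplanes of Fudenberg, Levine and Maskin [10].

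## 2. Model and results

There are $N\ge2$ players with finite action sets. An action profile $a$ determines expected flow payoffs $g(a)\in\mathbb R^N$, a drift $\mu(a)\in\mathbb R^d$ and intensities $\ell(a)\in(0,\infty)^m$. Either $d$ or $m$ may be zero. Player $i$ has discount rate $r_i>0$. Write $R=\operatorname{diag}(r_i)$ and $\mathbf 1=(1,\dots,1)$.

A *deviation* of $i$ from $a$ is a profile $a'$ that differs from $a$ exactly in coordinate $i$. Strategies are pure and public, and public randomisation is allowed.

### Discrete time

Player $i$ maximises the normalised discounted payoff with discount factor $e^{-r_i\Delta}$. After each period the players observe independent signals $\xi\sim\mathcal N(\Delta\mu(a),\Delta I)$ and $n_k\sim\text{Poisson}(\Delta\ell_k(a))$, $k\le m$.

We use only the following property of $\xi$. Its laws under different profiles are equivalent. Moreover, under each $a$ there is a centred statistic $Z$ of $\xi$ such that, as $\Delta\to0$, $\mathbb E ZZ^\top\to I$, $|Z|^2$ is uniformly integrable, and the likelihood ratio of $a'$ to $a$ is
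$$1+\sqrt\Delta\,(\mu(a')-\mu(a))\cdot Z+o(\sqrt\Delta)\quad\text{in }L^2.\tag{1}$$
So the results also cover, for example, random-walk signals with steps $\pm\sqrt\Delta$ and mean $\Delta\mu(a)$.

Let $E_\Delta(r)$ be the PPE payoff set. A point $w$ is *generated on* $L$ if there are a profile $a$ and a Borel function $f(\xi,n)$ with $w+f\in L$ such that, for every $i$ and every deviation $a'$ of $i$,
$$\mathbb E^af_i=(e^{r_i\Delta}-1)(w_i-g_i(a)),\tag{2}$$
$$(e^{r_i\Delta}-1)(g_i(a')-g_i(a))+\mathbb E^{a'}f_i-\mathbb E^af_i\le0.\tag{3}$$
We use two standard facts from [2], whose proofs do not require equal discount factors.

- $E_\Delta(r)$ is compact and convex, and its extreme points are generated on $E_\Delta(r)$.
- If a compact set $L$ is the convex hull of points generated on $L$, then $L\subset E_\Delta(r)$.

### Continuous time

A *public system* is a filtered probability space carrying a $d$-dimensional Brownian motion $X$ and unit-rate Poisson processes $J^1,\dots,J^m$ without common jumps. The filtration may contain additional public randomness, including at time $0$.

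A predictable action process $\alpha$ induces, by Girsanov's theorem on each finite horizon, a measure $P^\alpha$ under which $X$ has drift $\mu(\alpha)$ and $J^k$ has intensity $\ell_k(\alpha)$. Continuation values are
$$W^i_t=\int_t^\infty r_ie^{-r_i(s-t)}\,\mathbb E^\alpha[g_i(\alpha_s)\mid\mathcal F_t]\,ds .$$
The process $\alpha$ is a PPE if no predictable deviation of any player $i$ raises any $W_t^i$ with positive probability. Let $E(r)$ be the set of values $\mathbb EW_0$ over all PPE of all public systems.

### Assumptions

A *control* is a triple $c=(a,\sigma,u)$ with $\sigma\in\mathbb R^{N\times d}$ and $u=(u_1,\dots,u_m)$, $u_k\in\mathbb R^N$. It specifies the volatility and the jumps of $W$. The gain from a deviation $a'$ of player $i$ is
$$\Gamma_{a'}(c)=r_i(g_i(a')-g_i(a))+\Big[\sigma(\mu(a')-\mu(a))+\sum_k(\ell_k(a')-\ell_k(a))u_k\Big]_i .$$
Put $\Gamma(c)=\max_{a'}\Gamma_{a'}(c)$. The control *enforces* $a$ if $\Gamma(c)\le0$, and does so *strictly* if $\Gamma(c)<0$.

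**(A1) Pairwise identifiability.** For each $a$ and $i\ne j$, the span of the vectors $\mu(a')-\mu(a)$ over deviations of $i$ meets the corresponding span for $j$ only in $0$. The same holds with $(\mu,\ell)$ in place of $\mu$.

**(A2) Genericity.** Every enforceable profile is strictly enforceable. If $\lambda=\pm e_i$ and $a$ is enforced by a control with $\lambda^\top\sigma=0$ and $\lambda\cdot u_k\le0$ for all $k$, then $a$ is strictly enforced by such a control.

For $m=0$, (A1) is Sannikov's identifiability assumption. Neither assumption depends on $r$.

For fixed $(\mu,\ell)$, (A2) holds for all $g$ outside finitely many hyperplanes. Indeed, player $i$'s constraints involve only row $i$ of $(\sigma,u)$. Under each restriction on that row appearing in (A2), the vectors $(g_i(a')-g_i(a))_{a'}$ for which the constraints can be met form a polyhedral cone. In the interior of this cone they can be met strictly.

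### Results

Call $c$ *admissible at* $(w,K)$ if $\Gamma(c)\le0$ and $w+u_k\in K$ for all $k$. Define
$$H(w,\lambda,A;c)=\lambda\cdot\Big(R(g(a)-w)+\sum_k\ell_k(a)u_k\Big)-\tfrac12\operatorname{tr}(\sigma^\top A\sigma).$$
For a nonempty compact convex set $K$ with support function $h(\lambda)=\max_{w\in K}\lambda\cdot w$, consider the condition
$$\text{for a.e. }\lambda,\text{ some }c\text{ admissible at }(\nabla h(\lambda),K)\text{ has }H\big(\nabla h(\lambda),\lambda,D^2h(\lambda)^{-1};c\big)\ge0.\tag{$\star$}$$
Here $\operatorname{tr}(\sigma^\top Q^{-1}\sigma)$ means $\lim_{\kappa\downarrow0}\operatorname{tr}(\sigma^\top(Q+\kappa I)^{-1}\sigma)\in[0,\infty]$.

Let $K(r)$ be the largest set satisfying $(\star)$, which exists by Lemma 5, or $\emptyset$ if no set does. Call $r$ *regular* if $\theta\mapsto\operatorname{vol}K(r+\theta\mathbf 1)$ is continuous at $0$. This function is monotone by Lemma 6. Hence **on every line parallel to $\mathbf 1$, all but countably many $r$ are regular.**

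**Theorem 1.** *Assume* (A1) *and* (A2). *Let $r$ be regular, and suppose that $E(r)$, or merely $K(r)$, has nonempty interior. Then, in Hausdorff distance,*
$$\lim_{\Delta\to0}E_\Delta(r)=\overline{E(r)}=K(r).$$
*Moreover, every compact subset of $\operatorname{int}K(r)$ lies in $E_\Delta(r)$ for all small $\Delta$.*

**Corollary 2.** *Let $N=2$, $m=0$ and $r_1=r_2$, and assume* (A1) *and* (A2). *For all but countably many discount rates, $E_\Delta(r)\to\overline{E(r)}$. If $E(r)$ is empty, this means that $E_\Delta(r)$ is empty for small $\Delta$.*

Both follow from bounds that hold at every $r$.

**Theorem 3.**

(a) *Without* (A1) *or* (A2), *$K(r)$ contains $E(r)$ and every Hausdorff limit of sets $E_{\Delta_n}(r)$ with $\Delta_n\to0$.*

(b) *Assume* (A1) *and* (A2), *and let $\theta>0$. Every interior point of $K(r+\theta\mathbf 1)$ has a neighbourhood contained in $E(r)$ and in $E_\Delta(r)$ for all small $\Delta$.*

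**Proposition 4.** *Theorem 1 is false if regularity is dropped.*

I do not know whether the interior condition can be dropped in general.

## 3. Subsolutions

We use the following consequence of Alexandrov's theorem and Jensen's lemma [6, Theorem A.2 and Lemma A.3].

**(J)** A semiconvex function $\Phi$ is twice differentiable almost everywhere. If it has a local maximum at $\hat x$, then there are points of twice differentiability $x_n\to\hat x$, outside any prescribed null set, with $\nabla\Phi(x_n)\to0$ and $D^2\Phi(x_n)\le o(1)I$.

Let $K$ be nonempty, compact and convex. A *test* for $K$ is a triple $(w,\lambda,A)$ with $w\in K$, $\lambda\neq0$ and $A$ positive definite, such that for some radius $\rho>0$,
$$\lambda\cdot z+\tfrac12z^\top Az\le0\qquad(z\in K-w,\ |z|\le\rho).$$
For $\gamma\ge0$, call $K$ a *$\gamma$-subsolution* if for every test some $c$ admissible at $(w,K)$ has $H(w,\lambda,A;c)\ge\gamma|\lambda|$. A *subsolution* is a $0$-subsolution. Three elementary observations will be used repeatedly.

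**Growth.** If a test has $A\ge\kappa I$, then for all $z\in K-w$ and $|\chi|\le\kappa\rho/2$,
$$-\lambda\cdot z\ge\tfrac\kappa2|z|\min(|z|,\rho),\qquad-\lambda\cdot z\ge\chi\cdot z-\tfrac12\chi^\top A^{-1}\chi.\tag{4}$$
For $|z|\le\rho$ this is immediate. For $|z|>\rho$, apply the test to $\rho z/|z|$. In particular $w$ is the unique maximiser of $\lambda\cdot x$ on $K$. So $w$ is extreme, and admissible controls have $\lambda\cdot u_k\le0$.

**Compactness.** Let $K_n\to K$ and $(w_n,\lambda_n)\to(w,\lambda)$, and let $A_n\ge\kappa I$ with $\kappa>0$. If $c_n$ is admissible at $(w_n,K_n)$ and $H(w_n,\lambda_n,A_n;c_n)$ is bounded below, then $(c_n)$ is bounded. Its limit points are admissible at $(w,K)$.

**Approximation.** Let $K_n\to K$, let $(w,\lambda,A)$ be a test for $K$, and let $0<\kappa<1$. For large $n$ there are tests $(w_n,\lambda_n,\kappa A)$ for $K_n$, with a common radius, such that $(w_n,\lambda_n)\to(w,\lambda)$. Indeed, $\lambda\cdot(x-w)+\frac\kappa2(x-w)^\top A(x-w)$ has a strict local maximum on $K$ at $w$. Take for $w_n$ its maximiser on $K_n$ in a small closed ball around $w$, and for $\lambda_n$ its gradient there.

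**Lemma 5.**

(a) *$K$ is a subsolution if and only if it satisfies $(\star)$.*

(b) *If a subsolution exists, there is a largest one.*

(c) *Let $K$ be a $\gamma$-subsolution, $w\in K$, $\lambda\ne0$ and $A>0$. Suppose $\lambda\cdot z+\frac12z^\top Az\le o(|z|^2)$ on $K-w$. Then some $c$ admissible at $(w,K)$ has $H(w,\lambda,A;c)\ge\gamma|\lambda|$ and $\lambda^\top\sigma=0$.*

*Proof.* (a) Let $K$ be a subsolution. Let $h$ be twice differentiable at $\lambda\ne0$, with gradient $w$ and Hessian $Q$, and put $A=(Q+\kappa I)^{-1}$. For small $\chi$,
$$h(\lambda+\chi)\le(\lambda+\chi)\cdot w+\tfrac12\chi^\top A^{-1}\chi.\tag{5}$$
Taking $\chi=Az$ for small $z\in K-w$ shows that $(w,\lambda,A)$ is a test. Let $\kappa\downarrow0$. Compactness and the monotonicity of $H$ in $A$ give $(\star)$.

Conversely, assume $(\star)$. Any test satisfies (5), by (4). By (J), there are $\lambda_n\to\lambda$ at which the inequality in $(\star)$ holds, with $\nabla h(\lambda_n)\to w$ and $D^2h(\lambda_n)\le A^{-1}+o(1)I$. Monotonicity and compactness give the required control.

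(b) Put $\rho_*=\max_a|g(a)|\max_ir_i/\min_ir_i$, so that
$$x\cdot R(g(a)-x)\ge0\ \Longrightarrow\ |x|\le\rho_*.\tag{6}$$
If $w\neq0$ is a point of largest norm in a subsolution, then $(w,w,I)$ is a test, and (6) gives $|w|\le\rho_*$. The convex hull of two subsolutions is a subsolution, because test points are extreme. Hausdorff limits of subsolutions are subsolutions, by approximation and compactness. So the closed convex hull of all subsolutions is one.

(c) For $n\ge3$ and small $z\in K-w$, we have $-\lambda\cdot z\ge\frac12(1-\frac1n)z^\top Az$ and $\frac n2(\lambda\cdot z)^2\le-\frac1n\lambda\cdot z$. Hence $(w,\lambda,(1-\frac2n)A+n\lambda\lambda^\top)$ is a test. The corresponding controls have $n|\lambda^\top\sigma_n|^2$ bounded. Take a limit point. ∎

Lowering all discount rates by the same amount creates slack.

**Lemma 6.** *Let $\theta>0$, and suppose $K=K(r+\theta\mathbf 1)$ contains the closed ball of radius $s\ge0$ about $w_0$. Put $D=\operatorname{diag}(r_i/(r_i+\theta))$. Then $K_0=w_0+D(K-w_0)$ is a $\gamma$-subsolution for the rates $r$, with $\gamma=\theta s\min_iD_{ii}$. In particular $K(r+\theta\mathbf 1)\subset K(r)$.*

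*Proof.* A test $(w',\lambda',A')$ for $K_0$ gives a test $(w,\lambda,A)=(w_0+D^{-1}(w'-w_0),D\lambda',DA'D)$ for $K$. Let $c=(a,\sigma,u)$ be a control for this test at the rates $\hat R=R+\theta I$, and write $\hat H$ for $H$ at these rates. Since $R=D\hat R$, the control $c'=(a,D\sigma,Du)$ is admissible at $(w',K_0)$ for the rates $r$. Since $\hat R(I-D)=\theta I$,
$$H(w',\lambda',A';c')=\hat H(w,\lambda,A;c)+\theta\,\lambda\cdot(w-w_0)\ge\theta s|\lambda|\ge\gamma|\lambda'| .$$
For the last claim, take $s=0$ and note that $w_0\in K_0$. ∎

## 4. Proof of Theorem 3(a)

### Discrete time

Fix $a$ and write $\mathbb E=\mathbb E^a$. For a function $f(\xi,n)$ put
$$f_0=f(\cdot,0),\qquad\sigma=\Delta^{-1/2}\,\mathbb E[f_0Z^\top],\qquad u_k=\mathbb Ef(\cdot,e_k).$$
Suppose $f=O(1)$ and $\mathbb E|f_0|^2=O(\Delta)$. Then $\sigma=O(1)$. Under $a'$, the event $n=e_k$ has probability $\Delta\ell_k(a')+O(\Delta^2)$, and two or more jumps have probability $O(\Delta^2)$. By (1) and the Cauchy–Schwarz inequality,
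$$\mathbb E^{a'}f=\mathbb Ef_0+\Delta\sigma(\mu(a')-\mu(a))+\Delta\sum_k\ell_k(a')u_k+o(\Delta).$$
Therefore
$$\text{the left side of (3) equals }\Delta\,\Gamma_{a'}(a,\sigma,u)+o(\Delta).\tag{7}$$

Now let $E_\Delta(r)\to K$ along a sequence. We show that $K$ is a subsolution. By approximation and compactness, it suffices to consider a convergent sequence of tests $(w,\lambda,A)$ for $E_\Delta(r)$, with $A$ and the radius fixed, and to find bounded controls with $w+u_k\in E_\Delta(r)$, $\Gamma\le o(1)$ and $H\ge-o(1)$.

The point $w$ is extreme, so it is generated on $E_\Delta(r)$ by some $(a,f)$. Define $\sigma$ and $u$ as above. By convexity, $w+u_k\in E_\Delta(r)$. Equation (2) gives
$$\mathbb E[-\lambda\cdot f_0]=\Delta\,\lambda\cdot\Big(R(g(a)-w)+\sum_k\ell_k(a)u_k\Big)+O(\Delta^2).\tag{8}$$
Since $f$ is uniformly bounded, the first inequality in (4) yields $\mathbb E|f_0|^2=O(\Delta)$. So (3) and (7) give $\Gamma\le o(1)$.

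Apply the second inequality in (4) with $z=f_0$ and $\chi=\sqrt\Delta\,A\sigma Z\,1_{\{|Z|\le\Delta^{-1/4}\}}$. By uniform integrability,
$$\mathbb E[-\lambda\cdot f_0]\ge\tfrac\Delta2\operatorname{tr}(\sigma^\top A\sigma)-o(\Delta).$$
Together with (8), this gives $H\ge-o(1)$.

### Continuous time

Let $K$ be the closed convex hull of $E(r)$, assumed nonempty. We show that $K$ is a subsolution.

Fix a PPE $\alpha$ and a càdlàg version of $W$. Shifting time by $t$ and conditioning on a non-null event $F\in\mathcal F_t$ gives another public system and PPE. Thus $\mathbb E[W_t\mid F]\in E(r)$ for all such $F$, and so $W$ takes values in $K$.

Work under $P^\alpha$ on $[0,1]$. We have $dW=R(W-g(\alpha))\,dt+dY$ for a bounded martingale $Y$. Define predictable processes $\sigma$ and $u_k$ by requiring that $d\langle Y,X\rangle=\sigma\,dt$ and that $u_k\ell_k(\alpha)\,dt$ compensates $(W_t-W_{t-})\,dJ^k_t$. Then $W_{t-}+u_{k,t}$ is the conditional mean of $W_t$ at a jump of $J^k$, so it lies in $K$.

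By Girsanov's theorem, a deviation $\alpha'$ of player $i$ on $[0,1]$ gains
$$\mathbb E^{\alpha'}\!\int_0^1e^{-r_it}\,\Gamma_{\alpha'_t}(\alpha_t,\sigma_t,u_t)\,dt,$$
where the integrand is zero when $\alpha'_t=\alpha_t$. Choosing $\alpha'$ to maximise the integrand shows that $(\alpha_t,\sigma_t,u_t)$ is admissible at $(W_{t-},K)$ almost everywhere. This is the usual incentive condition of [4, 13].

Suppose a test $(w,\lambda,A)$ has no admissible control with $H\ge0$. With $\kappa$ and $\rho$ as in (4), put
$$\varphi(w+z)=\lambda\cdot z+\max_{|\chi|\le\kappa\rho/2}\big(\chi\cdot z-\tfrac12\chi^\top A^{-1}\chi\big).$$
This function is convex and nonpositive on $K$. It is at least $\lambda\cdot z$, and it equals $\lambda\cdot z+\frac12z^\top Az$ near $z=0$. By compactness there are small $\rho',\gamma>0$ such that $H(x,\nabla\varphi(x),A;c)\le-\gamma$ whenever $|x-w|\le\rho'$ and $c$ is admissible at $(x,K)$.

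Let $T$ be the minimum of $1$, the first Poisson time, and the first time that $|W-w|\ge\rho'$. Let $\widetilde W$ be $W$ with its jumps at Poisson times removed. Then $\widetilde W_T\in K$, and $\widetilde W$ has drift $R(W-g(\alpha))-\sum_k\ell_k(\alpha)u_k$. Its continuous quadratic variation dominates $\sigma\sigma^\top dt$. Itô's formula and the convexity of $\varphi$ give
$$0\ge\mathbb E\varphi(\widetilde W_T)\ge\lambda\cdot(\mathbb EW_0-w)+\gamma\,\mathbb ET .$$

Choose equilibria with $\lambda\cdot\mathbb EW_0\to\lambda\cdot w$. Then $\mathbb ET\to0$. Hence the probability that $T$ equals $1$ or a Poisson time tends to zero. Also
$$\mathbb E[\lambda\cdot(w-W_T)]\le\lambda\cdot(w-\mathbb EW_0)+C\,\mathbb ET\to0,$$
so $P^\alpha(|W_T-w|\ge\rho')\to0$ by (4). But one of these three events must occur, a contradiction. ∎

## 5. The comparison lemma

Assume (A1) and (A2) from now on. A *body* is a compact convex set with nonempty interior, and $\mathbb B$ is the closed unit ball.

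A boundary point $y$ of a body $L$ is *improvable* if there are $q\ne0$, a symmetric matrix $B\ge0$ and a control $c$ such that:

- $y+z\in\operatorname{int}L$ for all small $z\ne0$ with $q\cdot z+\frac12z^\top Bz\le0$;
- $\Gamma(c)<0$, $\ q^\top\sigma=0$, $\ y+u_k\in\operatorname{int}L$ for all $k$, and $H(y,q,B;c)>0$.

**Lemma 7.** *Let $K_0$ be a $\gamma$-subsolution with $\gamma>0$, and put $\varepsilon=\gamma/(2\max_ir_i)$. If a body $L$ contains $K_0+\varepsilon\mathbb B$ and $\partial L$ meets this set, then $L$ has an improvable point.*

*Proof.* We find a control for $K_0$ and move it to $\partial L$. Its volatility may blow up, and transfers between players degenerate near coordinate directions. An exponential perturbation balances these two effects.

Fix a large $M\ge2$ and let $\eta\downarrow0$. Constants $C$ depend on neither $M$ nor $\eta$, and $o(1)$ refers to $\eta\to0$ with $M$ fixed.

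**Step 1: a near-contact point.** Let $s(x)=\max_{|\lambda|=1}(\lambda\cdot x-h_L(\lambda))$ be the signed distance to $\partial L$, where $h_L$ is the support function of $L$. It is convex and $1$-Lipschitz. Let $\delta(x)=\operatorname{dist}(x,K_0)$ and $\psi=\delta^2/\varepsilon$. The function $\psi$ is convex, with $(2/\varepsilon)$-Lipschitz gradient.

Since $s\le-\varepsilon$ on $K_0$, the function $t=\delta-\varepsilon-s$ is nonnegative. We have the identity
$$s-\psi+\tfrac34\varepsilon=-t-(\delta-\tfrac\varepsilon2)^2/\varepsilon.$$
Both sides vanish halfway between a contact point and its nearest point in $K_0$. So
$$\Phi(x)=s(x)-\psi(x)+\tfrac34\varepsilon+\eta e^{M|x|^2/2}$$
has a positive maximum on $\{\delta\le\varepsilon\}$, attained in the interior when $\eta$ is small.

The function $\Phi$ is semiconvex. By (J), choose $x$ with $\delta(x)<\varepsilon$ at which $s$ and $\psi$ are twice differentiable and
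$$\Phi(x)>0,\qquad|\nabla\Phi(x)|\le\eta,\qquad D^2\Phi(x)\le\eta I.$$
Below, $s,\delta,t$ without arguments denote values at $x$. Put
$$\omega=\eta e^{M|x|^2/2},\quad q=\nabla s(x),\quad B=D^2s(x),\quad p=\nabla\psi(x),\quad A=D^2\psi(x).$$
Then $\eta\le\omega\to0$, $t\le\omega$, $\delta\to\varepsilon/2$, $s\to-\varepsilon/2$ and $|q|=1$. Also
$$|p-q-\omega Mx|\le\omega,\qquad\tfrac2\varepsilon I\ge A\ge B+\tfrac12\omega MI+\omega M^2xx^\top,\qquad B\ge0.\tag{9}$$

Let $w$ be the point of $K_0$ nearest to $x$, and let $y=x+|s|q\in\partial L$. Then $|y-w|\le\delta+|s|=\varepsilon+t$, and
$$s(y+z)\le s(x+z)-s(x)=q\cdot z+\tfrac12z^\top Bz+o(|z|^2).\tag{10}$$

**Step 2: a control for $K_0$.** For $z\in K_0-w$ we have $\delta(x+z)\le\delta(x)$, and hence $p\cdot z+\frac12z^\top Az\le o(|z|^2)$. Lemma 5(c) gives $c=(a,\sigma,u)$, admissible at $(w,K_0)$, with
$$p^\top\sigma=0,\qquad p\cdot u_k\le0,\qquad H(w,p,A;c)\ge\gamma|p|.$$
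Thus $\operatorname{tr}(\sigma^\top A\sigma)\le C$. By (9), $\omega M|\sigma|^2+\omega M^2|x^\top\sigma|^2\le C$. Since $q^\top\sigma=(q-p)^\top\sigma$, we obtain
$$\omega|\sigma|^2\le C/M,\qquad|q^\top\sigma|\le\omega M|x^\top\sigma|+\omega|\sigma|\le C\sqrt\omega.\tag{11}$$
Pass to a sequence $\eta\to0$ along which $a$ is constant and $q\to q_*$. Then also $p\to q_*$.

**Step 3: restoring tangency.** We claim that there are $\tau\in[2\omega,\sqrt\omega]$, a matrix $\tilde\sigma$ and a control $c^0=(a,\sigma^0,u^0)$ with
$$q^\top\tilde\sigma=q^\top\sigma^0=0,\qquad q\cdot u^0_k\le0,\qquad\Gamma(a,\tilde\sigma,u)\le C\tau,\qquad\Gamma(c^0)\le-1/C,\tag{12}$$
$$|\tilde\sigma-\sigma|^2+\tau(|\sigma^0|^2+|u^0|^2)\le C/M+o(1).\tag{13}$$

*Case 1: $q_*=\pm e_i$, and $a$ is enforced by some $(a,\bar\sigma,\bar u)$ with $q_*^\top\bar\sigma=0$ and all $q_*\cdot\bar u_k\le0$.*

By (A2) and a small perturbation, we may take this control to be strictly enforcing with $q_*\cdot\bar u_k<0$. Fix one such control for each of the finitely many pairs $(a,q_*)$. Put
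$$\tau=\sqrt\omega,\qquad\tilde\sigma=(I-qq^\top)\sigma,\qquad\sigma^0=(I-qq^\top)\bar\sigma,\qquad u^0=\bar u .$$
Then $\sigma^0\to\bar\sigma$, and (11) gives the claim.

*Case 2: otherwise.*

Let $\beta$ be the second largest of the numbers $|q_j|$. We first show that
$$\omega/\beta^2\le C/M+o(1).\tag{14}$$
This is clear if $q_*$ is not a coordinate direction.

Suppose $q_*=\pm e_i$. Consider all rows $(\sigma'_i,(u'_{k,i})_k)$ that satisfy player $i$'s incentive constraints at $a$, with $|u'_{k,i}|\le\operatorname{diam}K_0$ and $q_{*,i}u'_{k,i}\le0$. They form a closed set. None has $\sigma_i'=0$, since combining such a row with the other rows of $c$ would put us in Case 1. So $|\sigma'_i|\ge1/C$ on this set.

Every limit point of row $i$ of $c$ belongs to the set, because $p\cdot u_k\le0$. Hence $|\sigma_i|\ge1/C$ for small $\eta$, after enlarging $C$. Now
$$|q_i||\sigma_i|\le|q^\top\sigma|+N\beta|\sigma|.$$
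With (11), this gives $1/\beta\le C|\sigma|$, and then (14).

Choose $i\neq j$ with $|q_i|,|q_j|\ge\beta$. Let $V_i,V_j\subset\mathbb R^d$ be the spans in (A1). Then $V_i^\perp+V_j^\perp=\mathbb R^d$. Write $q^\top\sigma=\nu_i+\nu_j$, where $\nu_i\perp V_i$, $\nu_j\perp V_j$ and $|\nu_i|+|\nu_j|\le C|q^\top\sigma|$. Subtract $\nu_i/q_i$ from row $i$ of $\sigma$ and $\nu_j/q_j$ from row $j$. This changes no deviation gain. It produces $\tilde\sigma$ with $q^\top\tilde\sigma=0$ and $|\tilde\sigma-\sigma|\le C\sqrt\omega/\beta$.

Apply the same operation in $\mathbb R^{d+m}$ to a fixed control that strictly enforces $a$, using the second half of (A1). This gives $c^0$ of size at most $C/\beta$, with $q^\top\sigma^0=0$, $q\cdot u_k^0=0$ and $\Gamma(c^0)\le-1/C$. Take $\tau=2\omega$. The claim follows from (14).

**Step 4: a strict control for $L$.** Put $\vartheta=C_*\tau$ and define $c'=(a,\sigma',u')$ by
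$$\sigma'=(1-\vartheta)\tilde\sigma+\vartheta\sigma^0,\qquad u'_k=(1-\vartheta)u_k+\vartheta u_k^0-\tau q .$$
Then $q^\top\sigma'=0$. By (12), $\Gamma(c')\le C\tau-\vartheta/C$. This is negative for a constant $C_*$ independent of $M$ and $\eta$.

To locate the jump targets, write
$$y+u_k'=\big[w+(1-\vartheta)u_k\big]+(x-w)+\big[(|s|-\tau)q+\vartheta u^0_k\big].$$
The first bracket lies in $K_0$. Since $q\cdot u_k^0\le0$, the remaining terms have total norm at most
$$\delta+|s|-\tau+\frac{\vartheta^2|u^0_k|^2}{2(|s|-\tau)}\le\varepsilon+t-\tau+\tau\big(C/M+o(1)\big).$$
As $t\le\tau/2$, this is less than $\varepsilon$ for large $M$ and small $\eta$. So $y+u'_k\in\operatorname{int}L$.

Finally, (13) gives $u'-u\to0$ and $|\sigma'-(1-\vartheta)\sigma|\le C/\sqrt M+o(1)$. Since $0\le B\le A\le\frac2\varepsilon I$ and $\operatorname{tr}(\sigma^\top A\sigma)\le C$,
$$\operatorname{tr}(\sigma'^\top B\sigma')\le\operatorname{tr}(\sigma^\top A\sigma)+C/\sqrt M+o(1).$$
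Therefore
$$H(y,q,B;c')\ge\gamma-\varepsilon\max_ir_i-C/\sqrt M-o(1)>0$$
for large $M$ and small $\eta$. Replace $B$ by $B+\kappa I$ with $\kappa>0$ small. By (10), $y$ is improvable. ∎

## 6. Proof of Theorem 3(b)

### A set made of finitely many caps

A *cap over* a body $L$ consists of a ball $O=y+2\rho\mathbb B$, a convex quadratic polynomial $\varphi$ with $\nabla\varphi\ne0$ on $O$, and controls $c(x)=(a,\sigma(x),u)$ depending smoothly on $x\in O$. We require, for all $x\in O$:

1. $\Gamma(c(x))<0$, $\ \nabla\varphi(x)^\top\sigma(x)=0$, and $H(x,\nabla\varphi(x),D^2\varphi;c(x))>0$;
2. $x+u_k\in\operatorname{int}L$ for all $k$;
3. $x\in\operatorname{int}L$ if $\varphi(x)\le0$ and $|x-y|\ge\rho$.

The *region* of the cap is $\{x\in O:\varphi(x)\le0\}$. Its *top* is the part of the region where $|x-y|\le\rho$. A cap over $L$ is also a cap over every larger body.

Every improvable point $y$ is interior to the region of a cap. To see this, put
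$$\varphi(y+z)=q\cdot z+\tfrac12z^\top Bz-\kappa,\qquad\sigma(x)=\Big(I-\frac{\nabla\varphi(x)\nabla\varphi(x)^\top}{|\nabla\varphi(x)|^2}\Big)\sigma .$$
Conditions 1 and 2 hold for small $\rho$ by continuity. Condition 3 then holds for small $\kappa>0$ by compactness.

**Lemma 8.** *Let $K_0$ be a $\gamma$-subsolution with $\gamma>0$. There are a body $L$ with $K_0\subset\operatorname{int}L$ and finitely many caps over $L$ such that their regions lie in $L$ and $L$ is the convex hull of their tops.*

*Proof.* Start with the obstacle $L_0=K_0+\varepsilon\mathbb B$, where $\varepsilon$ is as in Lemma 7. Let $\mathcal L$ be the family of bodies obtained from $L_0$ in finitely many steps. Each step takes the convex hull of the current body and the region of a cap over it. Concatenating lists of steps shows that $\mathcal L$ is directed by inclusion.

The family is bounded. Take a ball centred at $0$, of radius at least $\rho_*$, that contains $L_0$. Suppose that some step is the first to leave this ball, and let $x$ be a point of largest norm in the new region. By condition 3, $x$ is interior to $O$. So $\nabla\varphi(x)$ is a positive multiple of $x$. By condition 2, $x\cdot u_k<0$. Condition 1 now gives $x\cdot R(g(a)-x)>0$, contradicting (6).

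Let $L_\infty$ be the closure of $\bigcup\mathcal L$. It is a body. By convexity and directedness, every compact subset of $\operatorname{int}L_\infty$ lies in the interior of some member of $\mathcal L$. Hence every cap over $L_\infty$ is a cap over some member, and its region lies in $L_\infty$. It follows that $L_\infty$ has no improvable point.

By Lemma 7, $L_0\subset\operatorname{int}L_\infty$. So $L_0\subset\operatorname{int}L$ for some $L\in\mathcal L$. An extreme point of $L$ is not in $L_0$, so it lies in one of the finitely many regions used to build $L$. By condition 3 it lies in the top of that region. ∎

Let $w_0\in\operatorname{int}K(r+\theta\mathbf 1)$. Lemmas 6 and 8 give such a body $L$ with $w_0\in\operatorname{int}L$. It does not depend on $\Delta$. It remains to show that $L$ consists of equilibrium payoffs.

### Exact equilibria in discrete time

We generate on $L$ each point $x$ in the top of each cap. All estimates are uniform in $x$, because there are finitely many caps and each is compact.

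Write $\sigma=\sigma(x)$ and $B=D^2\varphi$. Let $\bar Z$ be $Z1_{\{|Z|\le\Delta^{-1/10}\}}$ minus its mean, and put $S=\bar Z^\top\sigma^\top B\sigma\bar Z$. Set $f=u_k$ when $n=e_k$, and $f=0$ when there are two or more jumps. When $n=0$, set
$$f_0=\sqrt\Delta\,\sigma\bar Z+\Delta b-\frac\Delta2(S-\mathbb ES)\frac{\nabla\varphi(x)}{|\nabla\varphi(x)|^2}.$$
Choose the constant vector $b$ so that (2) holds exactly. Since $\mathbb Ef_0=\Delta b$,
$$b=R(x-g(a))-\sum_k\ell_k(a)u_k+O(\Delta).$$

We have the pointwise bounds $f_0=O(\Delta^{2/5})$ and $f_0-\sqrt\Delta\,\sigma\bar Z=O(\Delta^{4/5})$. It follows that $\mathbb E|f_0|^2=O(\Delta)$ and $\Delta^{-1/2}\mathbb E[f_0Z^\top]\to\sigma$. Since $\Gamma(c(x))<0$, (7) shows that (3) holds for small $\Delta$.

Because $\nabla\varphi(x)^\top\sigma=0$, for every realisation of $\xi$,
$$\begin{aligned}\varphi(x+f_0)&=\varphi(x)+\Delta\big(\nabla\varphi(x)\cdot b+\tfrac12\mathbb ES\big)+O(\Delta^{6/5})\\&=\varphi(x)-\Delta H(x,\nabla\varphi(x),B;c(x))+o(\Delta)\le0 .\end{aligned}$$
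Also $x+f_0\in O$ for small $\Delta$. So $x+f_0$ lies in the region of the cap, and hence in $L$. The other continuation values, $x+u_k$ and $x$, also lie in $L$.

Thus all the tops are generated on $L$, and $L\subset E_\Delta(r)$ for small $\Delta$.

### Equilibria in continuous time

By Carathéodory's theorem and measurable selection, assign to each point of $L$, in a Borel way, a lottery on the tops with that point as its mean. Let $U_0,U_1,\dots$ be uniform random variables, independent of each other and of $(X,J)$.

We construct a process $V$ in stages, starting from any point of $L$. At the start of stage $n$, reveal $U_n$ and use it to draw a cap and a point in its top from the lottery. Then play the cap's profile $a$ and let
$$dV=\Big(R(V-g(a))-\sum_k\ell_k(a)u_k\Big)dt+\sigma(V)\big(dX-\mu(a)\,dt\big)+\sum_ku_k\,dJ^k .$$
End the stage at the first Poisson event, when $V$ reaches $\partial O$, or after one unit of time, whichever comes first.

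Before a Poisson event, Itô's formula and condition 1 give $d\varphi(V)=-H\,dt\le0$. So $V$ stays in the region of the cap. At a Poisson event it jumps into $L$. The coefficients are bounded, and the top is at distance at least $\rho$ from $\partial O$. Hence each stage lasts a fixed positive time with conditional probability bounded below, and the stages do not accumulate.

Let $\alpha$ be the resulting action process, and let $\alpha'$ be a deviation of player $i$. The lottery jumps form a martingale orthogonal to $X$ and to the compensated $J^k$, so they remain fair under $P^{\alpha'}$. Under this measure the bounded process
$$e^{-r_it}V^i_t+\int_0^tr_ie^{-r_is}g_i(\alpha'_s)\,ds$$
has drift $e^{-r_it}\Gamma_{\alpha'_t}(c(V_t))\le0$ when $\alpha_t'\ne\alpha_t$, and drift zero otherwise. It is therefore a supermartingale, and a martingale when $\alpha'=\alpha$.

So $V$ is the continuation value of $\alpha$, and $\alpha$ is a PPE. Hence $L\subset E(r)$. ∎

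## 7. Proofs of the main results

**Proof of Theorem 1.** By Lemma 6, $U=\bigcup_{\theta>0}\operatorname{int}K(r+\theta\mathbf 1)$ is an open convex subset of $K(r)$. By regularity it has the same volume as $K(r)$, so $U=\operatorname{int}K(r)$. This set is nonempty by hypothesis and Theorem 3(a).

By Theorem 3(b), $U\subset E(r)$, and each compact subset of $U$ lies in $E_\Delta(r)$ for small $\Delta$. With Theorem 3(a), this shows that $\overline{E(r)}=K(r)$ and that every subsequential Hausdorff limit of $E_\Delta(r)$ equals $K(r)$. The sets $E_\Delta(r)$ are uniformly bounded, so Blaschke's selection theorem gives convergence. ∎

**Proof of Corollary 2.** Let $r$ be regular. If $K(r)$ has nonempty interior, apply Theorem 1. If it is empty, apply Theorem 3(a) and Blaschke's theorem.

Otherwise $K(r)$ is a point or a segment, so $D^2h=0$ almost everywhere. Then $(\star)$ forces $\sigma=0$. Thus for almost every $\lambda$, some static Nash profile $a$ has $\lambda\cdot g(a)\ge h(\lambda)$. So $K(r)$ lies in the convex hull of the static Nash payoffs, which lies in both $E(r)$ and $E_\Delta(r)$. Theorem 3(a) completes the proof. ∎

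**Proof of Proposition 4.** Take $r_1=r_2=1$ and the following payoffs.

| | $c$ | $d$ | $f$ |
|---|---|---|---|
| $C$ | $2,\ 0$ | $-1,\ -1$ | $-1,\ -1$ |
| $D$ | $3,\ -1$ | $0,\ 0$ | $-1,\ -1$ |
| $F$ | $-1,\ -1$ | $-1,\ -1$ | $0,\ 1$ |

There is no Brownian signal. There is one Poisson signal, with intensity $1$ when player 1 plays $C$ and intensity $2$ otherwise.

Player 2 does not affect the signal. So (A1) holds, and only the diagonal profiles are enforceable, in either time model. The profiles $(D,d)$ and $(F,f)$ are strict static equilibria. The profile $(C,c)$ is enforced exactly when player 1's jump is at most $-1$. So (A2) holds.

In continuous time, playing $(C,c)$ until the first signal and $(D,d)$ afterwards is a PPE with payoff $(1,0)$. Thus $E(r)$ contains the triangle with vertices $(0,0)$, $(0,1)$ and $(1,0)$.

Now let $\Delta<\log(4/3)$. Player 1's payoffs in $E_\Delta(r)$ lie in an interval $[0,v]$, where $v$ is attained at an extreme point. Suppose $v>0$. By (2), that point must be generated by $(C,c)$. Write player 1's continuation value as $v(1-\pi(n))$, with $0\le\pi\le1$. Let $\pi_C$ and $\pi_D$ be the means of $\pi$ under $C$ and $D$, and put $\kappa=e^\Delta-1$. Conditions (2) and (3) give
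$$\kappa(2-v)=v\pi_C,\qquad\kappa\le v(\pi_D-\pi_C).$$
Eliminating $v$ yields $\kappa\le2\pi_D-3\pi_C$.

The likelihood ratio of $D$ to $C$ is $2^ne^{-\Delta}$, which exceeds $3/2$ exactly when $n\ge1$. So the right side is largest for $\pi=1_{\{n\ge1\}}$. Therefore
$$\kappa\le2(1-e^{-2\Delta})-3(1-e^{-\Delta})=(1-e^{-\Delta})(2e^{-\Delta}-1)<\kappa,$$
a contradiction. Hence $v=0$ for all small $\Delta$, and $E_\Delta(r)$ does not converge to $\overline{E(r)}$. ∎

## References

1. D. Abreu, P. Milgrom, D. Pearce, Information and timing in repeated partnerships, *Econometrica* 59 (1991).
2. D. Abreu, D. Pearce, E. Stacchetti, Toward a theory of discounted repeated games with imperfect monitoring, *Econometrica* 58 (1990).
3. G. Barles, P. E. Souganidis, Convergence of approximation schemes for fully nonlinear second order equations, *Asymptotic Analysis* 4 (1991).
4. B. Bernard, Continuous-time games with imperfect and abrupt information, *Review of Economic Studies* 91 (2024).
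5. B. Bernard, C. Frei, The folk theorem with imperfect public information in continuous time, *Theoretical Economics* 11 (2016).
6. M. G. Crandall, H. Ishii, P.-L. Lions, User's guide to viscosity solutions of second order partial differential equations, *Bulletin of the AMS* 27 (1992).
7. E. Faingold, Y. Sannikov, unpublished work on $n$-player continuous-time repeated and stochastic games. I know this work only from a seminar abstract (Toulouse School of Economics, 5 March 2024), and the attribution is from memory.
8. D. Fudenberg, D. K. Levine, Continuous time limits of repeated games with imperfect public monitoring, *Review of Economic Dynamics* 10 (2007).
9. D. Fudenberg, D. K. Levine, Repeated games with frequent signals, *Quarterly Journal of Economics* 124 (2009).
10. D. Fudenberg, D. K. Levine, E. Maskin, The folk theorem with imperfect public information, *Econometrica* 62 (1994).
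11. D. Possamaï, C. Rossato, Golden parachutes under the threat of accidents, arXiv:2312.02101.
12. T. Sadzik, E. Stacchetti, Agency models with frequent actions, *Econometrica* 83 (2015).
13. Y. Sannikov, Games with imperfectly observable actions in continuous time, *Econometrica* 75 (2007).
14. Y. Sannikov, A. Skrzypacz, Impossibility of collusion under imperfect monitoring with flexible production, *American Economic Review* 97 (2007).
15. Y. Sannikov, A. Skrzypacz, The role of information in repeated games with frequent actions, *Econometrica* 78 (2010).
16. M. Staudigl, A new characterization of perfect public equilibrium payoffs in repeated games with imperfect public monitoring in continuous time, working paper (2015).
17. M. Staudigl, J.-H. Steg, On repeated games with imperfect public monitoring: from discrete to continuous time, *Journal of Dynamics and Games* 4 (2017).
18. T. Sugaya, A. Wolitzky, Monitoring versus discounting in repeated games, *Econometrica* 91 (2023).
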